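\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SE}{\mathcal{E}}
\newcommand{\SF}{\mathcal{F}}
\newcommand{\SL}{\mathcal{L}}
\newcommand{\SW}{\mathcal{W}}
\newcommand{\FF}{\mathsf{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
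\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mumax}{\overline{\mu}_{\max}}
\newcommand{\mumin}{\overline{\mu}_{\min}}

\begin{document}
\title[Wild automorphisms in positive characteristic]
{Wild automorphisms of projective varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An automorphism is wild if it preserves no non-empty proper closed subset. Reichstein, Rogalski and Zhang conjectured that abelian varieties are the only projective varieties with such an automorphism. We prove this in positive characteristic for all non-uniruled varieties, with no restriction on the dimension or the entropy. We also prove it, in every characteristic, for all varieties of dimension at most three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The base field $k$ is algebraically closed of characteristic $p\ge 0$, and varieties are integral. Following \cite{RRZ}, an automorphism $\sigma$ of a projective variety $X$ is {\it wild} if $\emptyset$ and $X$ are the only closed subsets which it preserves. Such automorphisms are the source of projectively simple twisted homogeneous coordinate rings (cf.~\cite[Proposition 0.1]{RRZ}). This paper concerns the following conjecture.

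\begin{conjecture}\label{conj} (cf.~\cite[Conjecture 0.3]{RRZ})
A projective variety with a wild automorphism is an abelian variety.
\end{conjecture}

The conjecture was posed and studied in characteristic zero. Curves and surfaces are treated in \cite{RRZ}, and varieties of Kodaira dimension zero are considered in \cite{Ki}. Oguiso and Zhang \cite[Theorem 1.2]{OZ} showed that a complex threefold with a wild automorphism is either abelian or Calabi--Yau. Jia and Wang \cite{JW} extended this to K\"ahler threefolds. These arguments rely on Hodge theory, the Beauville--Bogomolov decomposition and abundance in low dimension.

Our main result holds in all dimensions. Here $X$ is {\it uniruled} if it is dominated, not necessarily separably, by $\PP^1\times Y$ with $\dim Y=\dim X-1$.

\begin{theorem}\label{ThA}
Let $X$ be a non-uniruled projective variety over an algebraically closed field of characteristic $p>0$. If $X$ has a wild automorphism, then $X$ is an abelian variety.
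\end{theorem}

The second result removes both the Calabi--Yau alternative and the assumption on the base field from \cite[Theorem 1.2]{OZ}.

\begin{theorem}\label{ThB}
Conjecture \ref{conj} holds in dimension $\le 3$ over every algebraically closed field.
\end{theorem}

\begin{remark}
We do not settle Conjecture \ref{conj} for uniruled varieties of dimension $\ge 4$. Our proof of Theorem \ref{ThA} really uses $p>0$, since it specializes $X$ to a finite field through a chain of families over curves.
\end{remark}

The main difficulty is to exclude automorphisms of positive entropy when $K_X\equiv 0$. This is done in Theorem \ref{ThCY}. We construct polarizations $L_j$ of bounded volume with respect to which $\Omega_X$ is almost flat, and deduce from wildness that their Seshadri constants are bounded below at all points. This bound survives reduction to a suitable finite field. There, the absence of periodic points on $X$ produces a periodic curve, whose $L_j$-degree tends to zero. Proposition \ref{nefinv}, on invariant nef divisors, and Lemma \ref{isotriv} reduce Theorem \ref{ThA} to this case.

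Several ideas come from earlier work. The $\PP^1$-bundle over $V\times V$ in Section \ref{sect_nef}, and the comparison of its jets at a general point and over the diagonal, come from the proof of canonical non-vanishing in \cite{OAI}; see \cite{Su} for a version with Wronskians. Determinants of jets are also used in \cite{Et} and \cite{Xu}. Proposition \ref{fibration} is a substitute for the characteristic zero differentiation arguments of \cite{EKL} and \cite{HK}. The dimension count for periodic points is that of \cite{Fa}. Lemma \ref{isotriv} is of the kind proved in \cite{PZ}, and the treatment of divisorial contractions in Section \ref{sect_three} follows an idea of \cite{Le}.

\section{Preliminary results on wild automorphisms}

Wildness is unaffected by extension of algebraically closed fields. Indeed, a component of the Hilbert scheme which has a fixed point over the larger field has one over the smaller field. So we assume that $k$ is uncountable. We replace $\sigma$ by a positive power whenever convenient, and write $q(X)$ for the dimension of the Albanese variety.

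We also need {\it semilinear} automorphisms of a variety $Z$ over an algebraically closed field $\KK\supset k$, that is, scheme automorphisms covering an automorphism of $\KK$. They preserve intersection numbers and multiplicities, and wildness is defined as before.

A {\it rational fibration} of $Z$ is a field $\KK\subset\FF\subset\KK(Z)$ which is algebraically closed in $\KK(Z)$. Its general fibres are regarded as reduced closed subvarieties of $Z$. Its generic fibre defines a point of the Hilbert scheme of $Z$. Let $T$ be the closure of this point and $\SW\to T$ the universal family. Then $\SW\to Z$ is birational, and every automorphism preserving $\FF$ acts on $\SW$ and $T$. We call $\SW\to T$ the {\it Hilbert model} of $\FF$.

\begin{lemma}\label{basic} (cf.~\cite[Lemma 2.5]{OZ})
Let $\sigma$ be a wild, possibly semilinear, automorphism of $X$.
\begin{itemize}
\item[(1)] The nonzero powers of $\sigma$ are wild, and $X$ is smooth. A coherent sheaf which is invariant up to twisting by a line bundle is locally free. If $\sigma$ is linear, an invariant line bundle with a nonzero section is trivial.
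\item[(2)] Equivariant images of $X$ are wild. If $X'\to X$ is an equivariant, generically finite surjection of projective varieties, then $X'$ is wild and the morphism is a finite purely inseparable morphism followed by an \'etale one. In particular, $X'$ is uniruled if and only if $X$ is.
\item[(3)] Every invariant rational fibration is given by an equivariant morphism.
\end{itemize}
\end{lemma}

\begin{proof}
The union of the translates of a periodic closed set is invariant. So are the singular locus, the non-free locus of the sheaf, and the zero set of an eigensection. This gives (1). In (2), a non-empty invariant closed subset of $X'$ surjects onto $X$, so it is $X'$. The non-finite locus and the ramification locus of the separable part are invariant, hence empty. For (3), apply (2) to the Hilbert model.
\end{proof}

Let $X$ be a {\it wild variety}, by which we mean a projective $k$-variety with a $k$-linear wild automorphism $\sigma$. A {\it cover} of $X$ is a finite surjection from a variety which is equivariant for a power of $\sigma$. A {\it fibration} $f:X\to Y$ is an equivariant {\it smooth} surjection with connected fibres of positive dimension. We write $V$ for its geometric generic fibre, which is defined over $\KK=\overline{k(Y)}$. After extending the action from $k(Y)$ to $\KK$, we get a semilinear automorphism $\sigma$ of $V$. It is wild, since the closure in $X$ of the image of a proper invariant closed subset is proper and invariant.

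\begin{lemma}\label{smoothing}
\begin{itemize}
\item[(1)] Let $k\subset\FF\subset k(X)$ be a stable subfield of transcendence degree $<\dim X$. Then some cover of $X$ has a fibration whose base has function field finite over $\FF$.
\item[(2)] Let $f$ be a fibration of $X$, and $\FF\ne\KK(V)$ an invariant rational fibration of $V$. Then some cover of $X$ has a fibration whose fibres map into fibres of $f$, and whose geometric generic fibre is the normalization of the reduced geometric generic fibre of $\FF$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Enlarge $\FF$ to its algebraic closure in $k(X)$. If $p>0$, replace $\FF$ by $\FF^{1/p^e}$, and $X$ by its normalization in $k(X)\FF^{1/p^e}$, with $e\gg0$. Now $k(X)/\FF$ is a regular extension. The morphism of Lemma \ref{basic} (3) is generically smooth, hence smooth by wildness.

(2) The stabilizer of $\FF$ in $\Aut(\KK/k(Y))$ is open and normalized by $\sigma$. So $\FF$ is defined over a $\sigma$-stable finite extension of $k(Y)$, namely a field of $p^e$-th roots of the fixed field in the separable closure. Pass to the corresponding cover and apply (1).
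\end{proof}

For a vector bundle $E$ and a curve $C$, let $\mumax(E|_C)$ be the supremum of $\deg\Lambda/\deg\nu$, over all finite morphisms $\nu$ from smooth curves onto $C$ and all line subbundles $\Lambda\subset\nu^*E$. Put $\mumin(E|_C)=-\mumax(E^*|_C)$, and let $\|E\|_C$ be the larger of the two absolute values. In any characteristic, $\mumax$ and $\mumin$ are additive in tensor products, and $\|\Sym^aE\|_C$ and $\|\wedge^aE\|_C$ are at most $a\|E\|_C$ (cf.~\cite{La1}).

\begin{lemma}\label{psef}
Let $\sigma$ be a wild semilinear automorphism of $V$. A pseudo-effective divisor $D$ with $\sigma^*D\equiv D$ is nef.
\end{lemma}

\begin{proof}
Let $d=\dim V$ and let $H$ be very ample. The function
$$\nu(x)=\sup_{A\ {\rm ample}}\ \inf\{\mult_xG\mid 0\le G\equiv D+A\},$$
where $A$ and $G$ are $\Q$-divisors, is $\sigma$-invariant. Suppose that it takes a value $\nu>0$. Blow up $N=m^dH^d$ points, with exceptional divisors $E_i$. The class $H-\frac1{2m}\sum E_i$ is ample if the points form a complete intersection of members of $|mH|$. By openness, it is ample for suitable points in the dense set where $\nu(x)=\nu$. For such points $D-\frac{\nu}{2}\sum E_i$ is pseudo-effective. Hence $D.H^{d-1}\ge\frac\nu2N(2m)^{1-d}$, which is false for $m\gg0$.

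Thus $\nu$ vanishes identically. The leading term of an effective divisor $G$ along a curve $C$ shows that $G.C\ge-\|\Omega_V\|_C\mult_CG$. It follows that $D.C\ge0$.
\end{proof}

\begin{lemma}\label{abelian}
The Albanese map of a wild variety is surjective. If $X'\to X$ is a cover, then $X'$ is abelian if and only if $X$ is.
\end{lemma}

\begin{proof}
Let $A$ be an abelian variety on which $\sigma$ acts with linear part $\alpha$. Let $Y$ be wild and $R\subset Y\times A$ a closed subscheme stable under $\sigma\times\alpha$. For an infinitesimal neighbourhood $N$ of $0$, the sheaf $\OO_{R\cap(Y\times N)}$ is an invariant locally free quotient of $\OO_Y\otimes\OO_N$. Its determinant is trivial by Lemma \ref{basic}, so the quotient is constant. Thus the germ of $R_y$ at $0$ does not depend on $y$.

For a wild subvariety $Y\subset A$, take $R_y=Y-y$. We find that $Y$ is a coset, which proves the first assertion. For a purely inseparable cover $g:A\to X$, take $R=\{(y,a)\mid g(y+a)=g(y)\}$. Then $R=A\times G$, and $G$ is a subgroup scheme because $R$ describes an equivalence relation. Since $g$ is flat, $X=A/G$ is abelian.

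\'Etale covers of an abelian variety are abelian. Purely inseparable covers are purely inseparable images of its Frobenius twists, so they are abelian too. It remains to treat \'etale images. After taking a Galois closure, we have $X=A/\Gamma$, and we may assume that $\sigma$ centralizes $\Gamma$. For $\gamma\in\Gamma$, the image of $y\mapsto\gamma y-y$ is a coset on which $\alpha$ is wild. It contains a torsion point, as $\gamma$ has finite order. Torsion points are $\alpha$-periodic, so the coset is a point. Hence $\gamma$ is a translation (cf.~\cite[Lemma 2.8]{Ki}).
\end{proof}

\begin{lemma}\label{albfibre}
Let $f:X\to Y$ be a fibration with $q(V)>0$. Then a cover of $X$ has a morphism to an abelian variety which is non-constant on the general fibres over $Y$.
\end{lemma}

\begin{proof}
The Albanese variety of the generic fibre has good reduction on an invariant dense open set, hence everywhere. We get an abelian scheme $\mathcal A\to Y$ with $\sigma^*\mathcal A\cong\mathcal A$. Its Hodge line bundle is semi-ample, and has degree zero only on curves over which $\mathcal A$ is isotrivial \cite[V.2]{FC}. This line bundle is invariant, hence torsion. So $\mathcal A$ becomes a product $A\times Y'$ on the \'etale cover $Y'$ which trivializes its $\ell$-torsion, for an odd prime $\ell\ne p$. The Albanese torsor has finite order, so it has a finite map to $A_{k(Y')}$. The resulting rational map $X\times_YY'\dashrightarrow A$ is a morphism, since its source is smooth.
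\end{proof}

\begin{setup}\label{maxab}
A {\it maximal abelian fibration} is a fibration $g:X\to B$ onto an abelian variety, possibly a point, such that $q(X')=\dim B$ for all covers $X'$ of $X$. By Lemmas \ref{smoothing} and \ref{abelian}, every non-abelian wild variety has a cover with such a fibration.

A fibration $f$ of a cover of $X$ is {\it vertical} if its fibres map to points of $B$. In this case $q(V)=0$ by Lemma \ref{albfibre}. Consequently a divisor which is numerically trivial on $V$ is $\Q$-linearly equivalent to a pullback by $f$.
\end{setup}

\begin{lemma}\label{notbig}
Let $g:X\to B$ be a maximal abelian fibration. No divisor of $X$ restricts to a big and numerically invariant divisor on the geometric generic fibre.
\end{lemma}

\begin{proof}
Otherwise some multiple $M$ of the divisor has $\SE=g_*\OO(M)\neq0$ and $\sigma^*\SE\cong\SE\otimes N$ for a line bundle $N$. We show that any such bundle on a wild abelian variety acquires an invariant subsheaf of rank one on a cover. Such a subsheaf defines an invariant effective divisor on a cover of $X$, in the class of $M$ on the fibres, which is absurd.

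We use induction on $\dim B$. If $B$ is a point, take an eigenvector. Otherwise, pulling back by multiplication maps and twisting, we may make first $\det\SE$ and then $N$ trivial. Let $\alpha$ be the linear part of $\sigma$. Since $\sigma$ has no fixed point, the reduced identity component $B_0$ of $\ker(\alpha-1)$ is nonzero.

The bundles $\SE_y=(t_y^*\SE)|_{B_0}$ satisfy $\SE_{\sigma y}\cong\SE_y$. So the constructible set $\{y\mid\SE_y\cong\SE_0\}$ is invariant, and it equals $B$ by wildness. Hence $\SE_0$ is homogeneous, and contains $P|_{B_0}$ for some $P\in\Pic^0(B)$ by \cite[Theorem 4.17]{Mu}. Let $\pi:B\to B/B_0$ be the quotient. The bundle $\sigma^*P\otimes P^{-1}$ comes from $B/B_0$, so the induction hypothesis applies to $\SE'=\pi_*(\SE\otimes P^{-1})\ne0$. The formation of $\SE'$ commutes with base change. Therefore the evaluation map $\pi^*\SE'\otimes P\to\SE$ gives the required subsheaf.
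\end{proof}

\section{Preliminary results on Seshadri constants}

Let $Z$ be a normal projective variety of dimension $n$ and $Z^0$ a smooth dense open subset. Except in Lemma \ref{special}, we shall have $Z^0=Z$. For a $\Q$-divisor $L$ and $x\in Z^0$, let $\eps(L,x)$ be the supremum of $a/l$ such that $H^0(lL)$ separates $a$-jets at $x$. For $L$ ample this is the usual Seshadri constant $\inf L.C/\mult_xC$. We then have $L^e.W\ge\eps(L,x)^e\mult_xW$ for effective $e$-cycles $W$. Put $\eps(L)=\sup_x\eps(L,x)$. The set
$$U(L)=\{x\in Z^0\mid\eps(L,x)>1\}$$
is open.

We call $L$ {\it admissible} if some multiples of $L$ and of $2L-K_Z$ have no base point in $Z^0$. On a smooth $Z$, an ample $L$ with $L-K_Z$ nef is admissible. We write $|L|_\Q$ for the set of effective $\Q$-divisors which are $\Q$-linearly equivalent to $L$.

The bundle $J^l(M)$ of principal parts of order $<l$ of a line bundle $M$ has rank $r=\binom{l+n-1}{n}$ and determinant $rM+\frac{r(l-1)}{n+1}K_Z$. Sections $s_1,\dots,s_r$ of $M$ give a section of this determinant, their {\it Wronskian} $w$. Locally $w=\det(\partial^{[\alpha]}s_i)_{|\alpha|<l}$, with Hasse derivatives. Its divisor depends only on the span of the $s_i$, and
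\begin{equation}\label{wr}
\mult_xw\ge\sum_i\mult_xs_i-\sum_{|\alpha|<l}|\alpha|,\qquad
\mult_xw\ge\sum_i\max(\mult_xs_i-l,0).
\end{equation}
Suppose that $L$ is admissible, $M=l(1+\tau)L$ with $0\le\tau\le1$, and $w(y)\ne0$. Then $\frac1{rl}\operatorname{div}w\sim_\Q(1+\tau)L+\theta K_Z$ with $0\le\theta\le\frac12$. Adding an effective divisor which misses $y$, we obtain
\begin{equation}\label{pad}
G_w\in|L|_\Q,\qquad y\notin G_w,\qquad G_w\ge\tfrac1{3rl}\operatorname{div}w.
\end{equation}

\begin{lemma}\label{diff}
Put $c=2^{n+3}$. Let $L$ be admissible, $y\in U(L)$ and $G\in|L|_\Q$. Then there is $G'\in|L|_\Q$ with $y\notin G'$ such that, for all $x\in Z^0$,
$$1+\mult_xG\le c\,(1+\mult_yG)(1+\mult_xG').$$
\end{lemma}

\begin{proof}
Let $\tau=\frac12(1+\mult_yG)^{-1}$, let $l$ be sufficiently divisible, and let $s$ be an equation of $l\tau G$. The jets at $y$ of $s\cdot H^0(lL)$ fill the ideal generated by $s$ in $\OO_y/\mathfrak m_y^l$. This ideal has dimension at least $2^{-n}r$, as $\mult_ys<l/2$. So we can choose $r$ sections of $l(1+\tau)L$ with independent jets at $y$, at least $2^{-n}r$ of which are multiples of $s$. By \eqref{wr}, the divisor $G'=G_w$ satisfies $\mult_xG'\ge\frac13 2^{-n}(\tau\mult_xG-1)$.
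\end{proof}

\begin{lemma}\label{small}
For $n\ge2$ there is $c_0=c_0(n)\in(0,1)$ with the following property. Let $L$ be admissible and $y\in U(L)$. For every sufficiently divisible $l$ there is $G\in|L|_\Q$ with $y\notin G$ such that:
\begin{itemize}
\item[(1)] $\mult_xG\ge c_0$ whenever $0<\eps(L,x)\le c_0$ and some complete curve $C\subset Z^0$ through $x$ has $L.C\le2\eps(L,x)\mult_xC$;
\item[(2)] $\mult_WG\ge(u-1)/6$ whenever vanishing to order $ul$ along a subvariety $W$ of $Z^0$ imposes at most $l^n/(2\,n!)$ conditions on $H^0(lL)$.
\end{itemize}
The curve in {\rm(1)} always exists if $Z^0=Z$ and $L$ is ample.
\end{lemma}

\begin{proof}
Take $G=G_w$, where $w$ is the Wronskian of any $r$ sections of $lL$ with independent jets at $y$. In (2), a subspace of their span of dimension $\ge r/2$ vanishes to order $ul$ along $W$. So (2) follows from \eqref{wr}.

For (1), choose a rational $\delta\in[\frac12\eps(L,x),\eps(L,x))$. Then $L/\delta$ is admissible, and a general point of $C$ lies in $U(L/\delta)$. A member of $|L/\delta|_\Q$ not containing $C$ has multiplicity $\le4$ at $x$. By Lemma \ref{diff}, every $G_1\in|L|_\Q$ satisfies
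$$\mult_CG_1\ge\frac{\mult_xG_1}{5c}-\delta.$$
Put $c'=1/(20c)$ and take $c_0\le c'$. A section of $lL$ of order $\ge l/2$ at $x$ then has multiplicity $\ge c'l$ along $C$. So its leading form has multiplicity $\ge c'l$ at a fixed tangent direction of $C$. In each degree $\ge l/2$, the leading forms therefore lie in a subspace of codimension at least $N=(c'l)^{n-1}/(n-1)!$.

Choose a basis of the span adapted to the order of vanishing at $x$. For $a\le l$, at most $\binom{a+n-1}{n}-N\max(a-l/2,0)$ of its members have order $<a$. Summing over $a$ in \eqref{wr} gives $\mult_xw\ge Nl^2/8$. This is at least $3c_0rl$ for a suitable $c_0$.
\end{proof}

For the rest of this section, $Z=Z^0$ and $L$ is ample and admissible. Put $U=U(L)$ and $\deg W=L^{\dim W}.W$. Consider the closed sets
$$B(x,t)=\{y\mid1+\mult_xG\le t\,(1+\mult_yG)\ \text{for all}\ G\in|L|_\Q\}.$$
If $y\in B(x,t)$, then $B(y,t')\subset B(x,tt')$. If $x\in W\cap U$ and $G\not\supset W$, then $\mult_xG\cdot\mult_xW\le\deg W$. So Lemma \ref{diff} gives
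\begin{equation}\label{ball}
W\subset B\bigl(x,\,c(1+\deg W/\mult_xW)\bigr)\qquad(x\in W\cap U).
\end{equation}
The next lemma is a converse.

\begin{lemma}\label{bounded}
A subvariety $W\subset B(x,t)$ which meets $U$ lies in a subvariety whose degree is bounded in terms of $n$ and $t$.
\end{lemma}

\begin{proof}
Let $A(s)$ be the intersection of all $G\in|L|_\Q$ with $\mult_xG\ge s$. Such divisors have multiplicity $\ge1$ along $B(x,s/2)$. By Lemma \ref{diff}, $A(s)\cap U\subset B(x,c(1+s))$.

Put $s_0=2\lceil t\rceil$ and $s_{i+1}=2c(1+s_i)$. If $L^n\le s_n^n$, take $Z$ itself. Otherwise $A(s_n)\ne Z$. Choose $W\subset W_0\subset\dots\subset W_n$, where $W_i$ is a component of $A(s_i)$. For dimension reasons, $W_{i-1}=W_i=:W'$ for some $i$. Put $s=s_i$ and $e=\dim W'$. Then $W'\subset B(x,s/2)$.

For sufficiently divisible $l$, the variety $W'$ is a component of the base locus of $H^0(lL\otimes\mathfrak m_x^{ls})$, and all members have multiplicity $\ge l$ along it. Let $lP$ be the free part of this system on the blow-up of its base ideal. Intersecting $n-e$ general members, we get
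$$P^n\le P^{n-e}.L^e\le L^n-\deg W'.$$
By Fujita approximation, which holds in any characteristic \cite{LM}, $P^n$ tends to the volume of this graded system. That volume is at least $L^n-s^n$. Hence $\deg W'\le s^n$.
\end{proof}

\begin{proposition}\label{fibration}
Suppose that $1<\eps(L)\le\kappa$. Then $Z$ has a rational fibration such that:
\begin{itemize}
\item[(1)] its general fibres have positive dimension, and degree bounded in terms of $n$ and $\kappa$;
\item[(2)] it is invariant under every semilinear automorphism $\gamma$ with $\kappa L-\gamma^*L$ nef;
\item[(3)] each point of $U$ lies on only finitely many general fibres.
\end{itemize}
\end{proposition}

\begin{proof}
Since Chow varieties are proper, the subvarieties of a given dimension and of degree $\le b$ sweep out a closed set. Let $e(b)$ be the largest dimension for which this set is $Z$. Each $x\in U$ lies on a curve with $\deg C\le2\kappa\mult_xC$. By \eqref{ball} and Lemma \ref{bounded}, $e(b_0)\ge1$ for some bounded $b_0$.

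The same two facts give a function $\phi(b)\ge b$, depending only on $n$, with the following property.

$(*)$ Let $W$ and infinitely many distinct $W_i$ have dimension $e$ and degree $\le b$, and let $W_i\cap W\cap U\ne\emptyset$ for all $i$. Then some $W_i$ lies in a subvariety of dimension $>e$ and degree $\le\phi(b)$.

Indeed, all $W_i$ lie in $B(x,c^2(1+b)^2)$ for any $x\in W\cap U$. We apply Lemma \ref{bounded} to a component of the closure of their union which contains infinitely many of them.

As $e(b)$ is non-decreasing, there is a bounded $b\ge b_0$ with $e(b)=e(\phi(\kappa^nb))=:e$. Let $Z'\ne\emptyset$ be the open set of points of $U$ lying on no subvariety of dimension $>e$ and degree $\le\phi(\kappa^nb)$. Call a subvariety a {\it leaf} if it has dimension $e$ and degree $\le\kappa^nb$, and meets $Z'$. By $(*)$, a leaf meets only finitely many leaves inside $U$. So a general point lies on exactly one leaf, and that leaf has degree $\le b$.

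The covering family of leaves thus maps generically bijectively to $Z$. The functions which are constant on general leaves form a rational fibration with these leaves as general fibres. This gives (1) and (3). The image of a general leaf under $\gamma$ has degree $\le\kappa^nb$, so it is a leaf. This gives (2).
\end{proof}

\section{Invariant nef divisors}\label{sect_nef}

\begin{lemma}\label{circle}
Let $\sigma$ be a wild semilinear automorphism of a projective variety $V$ of dimension $d$ with $q(V)=0$. Let $D$ be a nef divisor which is not big, with $\sigma^*D\equiv D$ and $D-K_V$ nef. Assume that $D$ is big on the general fibres of every invariant rational fibration other than $\KK$ and $\KK(V)$. Then $D\equiv0$.
\end{lemma}

\begin{proof}
Suppose that $D\not\equiv0$. Taking a multiple, we may assume that $\sigma^*D\sim D$. Fix an ample $H$ and put $L=H+mD$ with $m\gg0$. Choose a rational $t\in[\frac12\eps(L),\eps(L))$. Since $D^d=0$, we have $t\le(L^d)^{1/d}=o(m)$. So $L/t$ is admissible. Also $\kappa L-\sigma^*L$ is nef for some $\kappa$ independent of $m$.

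Apply Proposition \ref{fibration} to $L/t$. A subvariety of positive dimension on which $D$ is big has degree $\ge m/t$. So the fibre can only be $V$, and
\begin{equation}\label{volV}
L^d\le C_1t^d
\end{equation}
with $C_1$ independent of $m$.

Subscripts $1,2$ denote pullbacks from the two factors of $V\times V$. Let $\pi:Z=\PP(\OO(D_1)\oplus\OO(D_2))\to V\times V$, with nef tautological class $\xi$. Put $\SL=L_1+L_2+m\xi$. This divisor is ample, and
$$\SL-\tfrac m2K_Z=H_1+H_2+\tfrac m2(D-K_V)_1+\tfrac m2(D-K_V)_2+2m\xi$$
is nef. The automorphism $\sigma\times\sigma$ and the exchange of the factors lift to $Z$, preserving $\xi$. The group $\mathbb G_m$ acts along the fibres of $\pi$. Projecting curves to the factors shows that $U(\SL/t)$ contains the inverse image of $U(L/t)\times U(L/t)$.

\begin{claim}
For any fixed $R$, we have $\eps(\SL)>Rt$ when $m\gg0$.
\end{claim}

\begin{proof}
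Suppose not. For arbitrarily large $m$, Proposition \ref{fibration} gives a rational fibration $\FF$ of $Z$, invariant under $\sigma$ and the exchange, whose general fibres $W$ have bounded degree with respect to $\SL/t$. The variety $Z$ and the fibres of $\pi$ have degree $\ge m/t$, so $W$ is neither of these.

We first show that $W$ misses the indeterminacy locus. Let $\SW\to T$ be the Hilbert model. Suppose that a component of the exceptional locus of $\SW\to Z$ dominates $T$. Being periodic, it surjects onto each factor $V$. So its general point lies over a general point of $T$ and over a point $z\in U(\SL/t)$. By Zariski's main theorem, $z$ lies on infinitely many general fibres. This contradicts Proposition \ref{fibration} (3).

Let $M$ be the line bundle on $Z$ which defines $Z\dashrightarrow T\subset\PP^N$. It is trivial on $W$. Hence $\FF$ consists exactly of the ratios of sections of powers of $M$. Since $q(V)=0$, a given power of $M$ is $A_1+A'_2+a\xi$ for some divisors $A,A'$ on $V$. Its space of sections has the weight decomposition
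\begin{equation}\label{weights}
\bigoplus_{i=0}^aH^0(V,A+iD)\otimes H^0(V,A'+(a-i)D).
\end{equation}
Let $\FF_1,\FF_2$ be the intersections of $\FF$ with the function fields of the factors, and $W_1,W_2\subset V$ their general fibres. By \eqref{weights}, the field $\FF$ is generated by $\mathbb G_m$-eigenfunctions, and its subfield of weight zero is $\FF_1\FF_2$. Thus $W$ maps onto $W_1\times W_2$.

By symmetry $\dim W_1=\dim W_2$. This dimension is positive, because $W$ is not a fibre of $\pi$. If it is less than $d$, then $D$ is big on $W_1$. A general fibre of $W\to W_1$ meets $U(\SL/t)$, so it has degree $\ge1$. Hence $\deg W\ge m/t$, which is impossible.

So the subfield of weight zero is $\KK$. As $W\ne Z$, there is $h\in\FF$ of weight $i\ne0$. The ratio $\sigma^*h/h$ has weight zero, so it is constant. The components of $\operatorname{div}h$ coming from the first factor thus form an invariant divisor on $V$, linearly equivalent to $\pm iD$. It is zero by wildness. This contradicts $D\not\equiv0$.
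\end{proof}

Let $\Delta\subset V\times V$ be the diagonal. Then $\pi^{-1}(\Delta)=V\times\PP^1$, and $\SL$ restricts to $2H+3mD$ on each copy of $V$. By \eqref{volV}, $\eps(\SL,z)\le3C_1^{1/d}t$ for all $z\in\pi^{-1}(\Delta)$. Fix a large integer $R$ and apply Lemma \ref{small} (1) to $\SL/(Rt)$. We obtain a nonzero section of some $l\SL$ with multiplicity $\ge c_0Rtl$ along $\pi^{-1}(\Delta)$.

Each of its weight components, as in \eqref{weights}, has at least this multiplicity along $\Delta$. Restrict a nonzero component to $V\times\{x\}$, with $x\in U(L/t)$ general. We get a member of $|lL+iD|$, where $0\le i\le lm$, with multiplicity $\ge c_0Rtl$ at $x$. Hence $c_0Rt^d\le2L^d$. For large $R$ this contradicts \eqref{volV}.
\end{proof}

We shall use the following consequence of the duality of cones \cite[Theorem 2.22]{FL} and of bend and break \cite[II.5.8]{Ko2}. Let $D$ be a nef Cartier divisor on a smooth projective $d$-fold $V$.

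$(\dagger)$ If $K_V+2dD$ is not pseudo-effective, then $V$ is covered by rational curves of $D$-degree zero.

Indeed, there is a covering family of curves $C$ with $(K_V+2dD).C<0$. Through their points pass rational curves of $D$-degree at most $2d\,D.C/(-K_V.C)<1$.

\begin{proposition}\label{nefinv}
Let $g:X\to B$ be a maximal abelian fibration with geometric generic fibre $V_0$. Let $D$ be a divisor on $X$ which is nef and numerically invariant on $V_0$. Then $D|_{V_0}\equiv0$.
\end{proposition}

\begin{proof}
We use induction on $d=\dim V_0$. Suppose first that $D|_V\equiv0$ for some vertical fibration $X'\to Y$. Then $D$ descends to $Y$ by \ref{maxab}. If $\dim Y=\dim B$ we are done. Otherwise the induction hypothesis applies to a cover of $Y$. It remains to show that such a vertical fibration exists. Assume that it does not.

Then $V_0$ is not covered by curves of $D$-degree zero. For if it were, $\eps(H+mD)$ would be bounded as $m\to\infty$, where $H$ is a fixed sufficiently ample divisor on $V_0$. The fibres given by Proposition \ref{fibration} would have bounded degree, so $D$ would be numerically trivial on them for $m\gg0$. Lemma \ref{smoothing} (2) would then give a vertical fibration as above.

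By $(\dagger)$ and Lemma \ref{psef}, $K_X+2dD$ is nef on $V_0$. Put $D'=K_X+(2d+1)D$. It is not big on $V_0$, by Lemma \ref{notbig}. Choose a vertical fibration with $\dim V$ minimal such that $D'|_V$ is not big and $D'|_V-K_V$ is nef.

Let $W$ be the normalized reduced geometric generic fibre of a non-trivial invariant rational fibration of $V$. By \cite[Theorem 4.2]{Ta}, $K_V|_W-K_W$ is linearly equivalent to an effective divisor (which is zero if $p=0$). So it is nef by Lemma \ref{psef}, and hence $D'|_W-K_W$ is nef. By Lemma \ref{smoothing} (2) and minimality, $D'|_W$ is big. Now Lemma \ref{circle} gives $D'|_V\equiv0$. Both $D$ and $D'-D$ are nef on $V$, so $D|_V\equiv0$, contrary to our assumption.
\end{proof}

\begin{corollary}\label{radius}
In this situation, $\sigma^*$ has spectral radius $>1$ on the image of $N^1(X)$ in $N^1(V_0)$.
\end{corollary}

\begin{proof}
Otherwise a power of $\sigma^*$ is unipotent on this lattice. For $H$ ample, the leading coefficient of the polynomial $m\mapsto\sigma^{m*}H|_{V_0}$ is then a nonzero, rational, nef and invariant class.
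\end{proof}

\section{The case of numerically trivial canonical class}

This section proves the following theorem. Here $X$ may be uniruled.

\begin{theorem}\label{ThCY}
Let $p>0$ and let $X$ be a wild variety of dimension $d>0$. Assume that $q(X')=0$ for all covers $X'$, and that $k$ and $k(X)$ are the only invariant rational fibrations of $X$. Then $K_X\not\equiv0$.
\end{theorem}

We begin with two lemmas which do not involve $\sigma$.

\begin{lemma}\label{curv}
Let $X$ be a smooth projective $d$-fold with $K_X\equiv0$, and $L$ an ample $\Q$-divisor. If a curve $C$ contains a point with $\eps(L,x)>\delta$, then $\|\Omega_X\|_C\le2d^2\,L.C/\delta$.
\end{lemma}

\begin{proof}
We may assume $\delta=1$. On $\PP(\Omega_X)$ let $\xi$ be the tautological quotient of $\Omega_X$ and $\mathcal S$ its kernel. A point of $\PP(\Omega_X)$ is a subscheme of length two, with ideal $I=(z_1^2,z_2,\dots,z_d)$ in suitable coordinates. The spaces $\OO(2lL)/I^l$ form a vector bundle, which is generated by global sections over $U(L)$ for sufficiently divisible $l$.

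This bundle is filtered by the bundles $\xi^a\otimes\Sym^b\mathcal S\otimes\OO(2lL)$ with $\lfloor a/2\rfloor+b<l$. The averages of $a$ and $b$ are asymptotic to $2l/(d+1)$ and $(d-1)l/(d+1)$. So its determinant is asymptotically a positive multiple of $\xi+K_X+2(d+1)L$. This class is therefore non-negative on curves meeting the inverse image of $U(L)$. Thus $\mumin(\Omega_X|_C)\ge-2(d+1)L.C$. The lemma follows, since $\Omega_X|_C$ has degree zero.
\end{proof}

\begin{lemma}\label{special}
Let $\pi:Z\to T$ be a morphism from a normal projective $n$-fold onto a smooth curve, $n\ge2$. Assume that $\pi$ is smooth with connected fibres over a dense open set $T^0$, and that $K_Z$ is torsion on $Z^0=\pi^{-1}(T^0)$. Given $\delta,v>0$, there are $\delta'>0$ and $N_0$ with the following property.

Let $L$ be a $\pi$-ample $\Q$-divisor on $Z^0$. Suppose that on the geometric generic fibre $L$ has volume $\le v$, and Seshadri constant $>\delta$ at every point. Then at most $N_0$ fibres over $T^0$ contain a point where the Seshadri constant of $L$ on the fibre is $\le\delta'$.
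\end{lemma}

\begin{proof}
After scaling we take $\delta=1$, and we show that $\delta'=c_0$ works. Constants below do not depend on $L$. Extend $L$ to $Z$ and fix a fibre $F\subset Z^0$. Call a divisor {\it free} if some multiple has no base point on the generic fibre. Adding a multiple of $F$, we may assume that $L$ is free and $L-F$ is not.

If a space of sections of $l_0L$ has no base point on the generic fibre, then the section ring of $l_0L$ on that fibre is a finite module over the algebra generated by the space. Hence
\begin{equation}\label{mumin}
\mu_{\min}(\pi_*\OO(lL))\ \text{is bounded below as $l$ runs over the multiples of $l_0$.}
\end{equation}
The same argument applies to subsheaves defined by multiplicities proportional to $l$ at finitely many points of $Z^0$, provided the space satisfies these conditions.

By \eqref{mumin}, $\pi_*\OO(l(L+F))$ is globally generated for sufficiently divisible $l$. So for a suitable constant $a_0$, the divisor $M=L+a_0F$ is admissible, and
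$$\min(\eps(L|_{F_x},x),2)\le\eps(M,x)\le\eps(L|_{F_x},x),$$
where $F_x$ is the fibre through $x\in Z^0$. In particular $U(M)$ contains the general fibres.

Suppose that $G\in|M|_\Q$ and $G\ge aF$. At any point $y$ of a general fibre we have $\mult_yG\le v$. Applying Lemma \ref{diff} at all these points shows that $M-a'F$ is free for rational $a'\le\frac{1+a}{c(1+v)}-1$. As $L-F$ is not free, $a$ is bounded. Hence $\mu_{\max}(\pi_*\OO(lM))=O(l)$, with a bounded constant. We obtain, for $l\gg0$,
\begin{equation}\label{degbound}
1\le\vol(M)\le C_2,\qquad\deg\pi_*\OO(lM)\le C_2l^n.
\end{equation}

Let $x_1,\dots,x_N$ be points of distinct fibres with $\eps(L|_{F_{x_i}},x_i)\le c_0$. Let $m_i$ be the supremum of the multiplicities at $x_i$ in $|M|_\Q$. Let $\psi_i(u)$ be the loss of volume caused by imposing multiplicity $u$ at $x_i$. Consider an infinitesimal Okounkov body of $M$ at $x_i$ \cite{LM}, whose first coordinate ranges over $[0,m_i]$. Its convexity gives
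$$(u/m_i)^n\vol(M)\le\psi_i(u)\le n(u/m_i)\vol(M)\qquad(0\le u\le m_i).$$
So Lemma \ref{small} (2) applies at $x_i$ with $u=m_i/(3nC_2)$. Part (1) applies too, with a curve in the fibre. Together they give a constant $c_1>0$ and members of $|M|_\Q$, with no common point on a general fibre, having multiplicity $\ge c_1m_i$ at every $x_i$.

These multiplicity conditions define a subsheaf of $\pi_*\OO(lM)$ of colength at least $(Nc_1^n/n!-o(1))l^n$. Its degree is at least $-O(l^{n-1})$, by the variant of \eqref{mumin}. Now \eqref{degbound} gives $N\le n!\,C_2/c_1^n$.
\end{proof}

\begin{setup}
{\bf Proof of Theorem \ref{ThCY}.}
Suppose that $K_X\equiv0$. Then $K_X$ is torsion, and all ample $\Q$-divisors are admissible. Fix an ample $H$ and $\kappa\ge2$ such that $\kappa H-\sigma^{*}H$ and $\kappa H-(\sigma^{-1})^*H$ are nef.

The dynamical degrees $\lambda_e=\lim_j(H^{d-e}.(\sigma^{j*}H)^e)^{1/j}$ form a log-concave sequence with $\lambda_0=\lambda_d=1$ (cf.~\cite{Da}). By Corollary \ref{radius}, $\lambda_1>1$. Xie \cite{Xi} proved, in any characteristic, that a map with one dynamical degree strictly larger than all the others has Zariski dense periodic points. So the maximum of the $\lambda_e$ is attained at least twice. Replacing $\sigma$ by $\sigma^{-1}$ if necessary, we may assume that it is first attained at an index $i$ with
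$$0<i<d/2.$$
Choose a rational $\rho$ with $1<\rho<\lambda_i/\lambda_{i-1}$. Put $A=\alpha_jH$ and $B=\alpha_j\rho^{-j}\sigma^{j*}H$. Since $\lambda_e\rho^{-e}$ is maximal only at $e=i$, we can choose $\alpha_j\in\Q_{>0}$ so that, as $j\to\infty$,
\begin{equation}\label{mixed}
A^{d-i}.B^i\to1,\qquad A^{d-e}.B^e\to0\quad(e\ne i).
\end{equation}
In particular $\alpha_j\to0$. Put $L_j=A+B$.

Let $\mathcal K$ be the set of $\Q$-divisors $L=aH+a'\sigma^{j*}H$ with $a,a'>0$ and $1\le L^d\le2^d$. For fixed $s\in\Q_{>0}$ and $j\gg0$, it contains
$$L_{j,s}=s^iA+s^{i-d}B.$$
For a subvariety $W$ put $\eps(L,W)=\sup_{x\in W}\eps(L,x)$. For $L\in\mathcal K$, this number changes by a factor of at most $\kappa$ when $W$ is replaced by $\sigma(W)$.
\end{setup}

\begin{claim}\label{cl1}
There is $\delta_1>0$ such that, for all $L\in\mathcal K$, the set $\{x\mid\eps(L,x)\le\delta_1\}$ has codimension $\ge2$.
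\end{claim}

\begin{proof}
Apply Proposition \ref{fibration} to a multiple of $L$ with Seshadri constant in $(1,2]$. The fibre must be $X$. Hence $\eps(L)>\delta_0$ for a rational $\delta_0>0$ independent of $L$.

Let $W$ be a prime divisor with $\eps(L,W)\le c_0\delta_0\kappa^{-N}$. The divisors $\sigma^a(W)$, $0\le a\le N$, are distinct. By Lemma \ref{small} (1), some member of $|L|_\Q$ contains each of them with multiplicity $\ge c_0\delta_0$. So the sum of their degrees is bounded. Thus any prescribed number of consecutive ones can be found with total degree $O(1/N)$.

Since $q(X)=0$, the group $\Pic(X)$ is annihilated by a fixed nonzero integral polynomial in $\sigma^*$. Separating its positive and negative terms, we get two distinct linearly equivalent effective divisors of degree $O(1/N)$. Some member of their pencil contains a point with $\eps(L,x)>\delta_0$, so it has degree $\ge\delta_0^{d-1}$. This bounds $N$.
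\end{proof}

We shall count sections in the following way. Let $\SF$ be a subsheaf of a vector bundle on a reduced equidimensional projective scheme $W$ of dimension $n$. Let the curve $\Gamma$ be cut out by $n-1$ sections of $\OO(1)$ which form a regular sequence on $\SF$ and on the quotient. Then
\begin{equation}\label{count}
h^0(W,\SF(a))\le\sum_{a_1,\dots,a_{n-1}\ge0}h^0(\Gamma,\SF|_\Gamma(a-a_1-\dots-a_{n-1})).
\end{equation}
On an integral curve, a subsheaf of rank $r'$ of a bundle $E$ has at most $r'(\mumax(E)+1)$ independent sections if $\mumax(E)\ge0$, and none otherwise.

\begin{claim}\label{cl2}
Fix $\delta,\theta>0$. For $j\gg0$, every curve $C$ with $\eps(L_j,C)>\delta$ satisfies $\|\Omega_X\|_C\le\theta\,L_j.C$.
\end{claim}

\begin{proof}
Write $L=L_j$. Choose $b$ with $bA$ and $bB$ very ample, and put $\OO(1)=\OO(bL)$. Let
$$X=X_d\supset\dots\supset X_2=S\supset X_1=\Gamma$$
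be cut out by divisors each of which is the sum of very general members of $|bA|$ and $|bB|$. Below, $o(1)$ is a quantity which tends to zero if first $l\to\infty$ and then $j\to\infty$.

{\it Step 1: the slopes and $c_2$ are small.}
Fix $R>2d^2/\delta_1$ with $R\geq1$. By Claim \ref{cl1} and Lemma \ref{curv}, for fixed $s$ and $j\gg0$, every curve $C'\subset S$ has $\|\Omega_X\|_{C'}\le(2d^2/\delta_1)L_{j,s}.C'$. So the twists of $\Omega_X|_S$ and $T_X|_S$ by $RL_{j,s}$ are ample.

A component of $\Gamma$ has class $b^{d-1}A^{d-1-e}B^e$. By \eqref{mixed}, $L_{j,s}.A^{d-1-e}.B^e$ tends to $s^i$, $s^{i-d}$ or $0$. Each limit can be made arbitrarily small by the choice of $s$. Hence the sum of $\|\Omega_X\|$ over the components of $\Gamma$ is $o(1)b^{d-1}$.

On a component of $S$, the inequality $c_2\le c_1^2$ for nef twisted bundles gives
$$c_2(X).A^{d-2-e}.B^e\le d^2R^2\,L_{j,s}^2.A^{d-2-e}.B^e.$$
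The last intersection number tends to $s^{2i}$, $2s^{2i-d}$, $s^{2i-2d}$ or $0$. Since $2i\ne d$, each limit can again be made small. Hence $c_2(X).L^{d-2}\le o(1)$.

{\it Step 2: sections.}
Let $E=(\Sym^lT_X)^*$, and let $r$ now denote its rank. For an integer $a$ put $t=ab/l$ and $t_+=\max(t,0)$. Let $\SF\subset E$ be a saturated subsheaf of rank $r'$, with respect to which the flag is general. Then $h^0(\Gamma,\SF(a))$ vanishes for $t\le-R$. For $|t|\le R$ it is at most $r'lb^{d-1}(t_+L^d+o(1))$, by Step 1. So \eqref{count} gives
\begin{equation}\label{upper}
h^0(X_n,\SF(a))\le r'l^nb^{d-n}\bigl(t_+^nL^d/n!+o(1)\bigr)\qquad(|t|\le R).
\end{equation}
The same bound holds for $E^*\otimes\omega_X$, and by Serre duality it bounds $h^2(S,E(a))$. Riemann--Roch gives
$$\chi(S,E(a))=rl^2b^{d-2}\Bigl(\frac{t^2L^d}2-\frac{c_2(X).L^{d-2}}{d(d+1)}+o(1)\Bigr).$$
Put $\chi_1=h^0-h^1$. We obtain
$$\chi_1(S,E(a))\ge rl^2b^{d-2}\bigl(t_+^2L^d/2-o(1)\bigr)\qquad(|t|\le R).$$
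For $t\le-R$ and $l\gg0$ we have $H^1(S,E(a))=0$, by duality and Fujita vanishing on $\PP(T_X|_S)$. So $\chi_1\ge0$ in that range.

The restriction sequences give $\chi_1(X_n,E(a))-\chi_1(X_n,E(a-1))\ge\chi_1(X_{n-1},E(a))$. Also $\chi_1(X_n,E(a))=0$ for $n\ge2$ and $a\ll0$. Summing, we find for any fixed rational $\tau\in(0,1)$ that
$$h^0(X,E\otimes\OO(\tau lL))\ge rl^d\bigl(\tau^dL^d/d!-o(1)\bigr).$$
Let $\SF\subset E$ be the saturated subsheaf generated by these sections. Only countably many such sheaves occur, so the flag may be taken general for all of them. By \eqref{upper}, $r'=(1-o(1))r$. Taking the wedge product of $r'$ sections, we get
$$0\ne w\in H^0\bigl(X,\wedge^{r'}E\otimes\OO(r'\tau lL)\bigr).$$

{\it Step 3: vanishing of $w$.}
Suppose that $\eps(L,C)>\delta$ and $\|\Omega_X\|_C>\theta L.C$. Since $K_X\equiv0$, there are a smooth curve $C'$, finite over $C$, and a line subbundle $\Lambda\subset T_X|_{C'}$ with $\deg\Lambda\ge\frac\theta{2d}L.C'$.

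Put $m=\lfloor\gamma l\rfloor$ with $0<\gamma<\frac14$. Locally on $C'$, the pullback of $J^m(T_X)$ is free over $\OO_{C'}[z_1,\dots,z_d]/(z)^m$. Choose a basis $v_1,\dots,v_d$ such that $v_1$ spans $\Lambda$ modulo $(z)$. The span of the monomials
$$z^\beta v^\alpha,\qquad|\alpha|=l,\quad\alpha_2+\dots+\alpha_d\le m+|\beta|,$$
is independent of these choices. It is a subbundle $\mathcal P\subset J^m(\Sym^lT_X)|_{C'}$, with graded pieces $\Sym^a\Omega_X\otimes\Lambda^{l-m-a}\otimes\Sym^{m+a}T_X$ for $a<m$. Therefore
$$\mumin(\mathcal P)\ge(l-2m)\deg\Lambda-3m\|\Omega_X\|_{C'},\qquad
\mumax(J^m(\tau lL)|_{C'})\le\tau l\,L.C'+m\|\Omega_X\|_{C'}.$$
By Lemma \ref{curv}, we can fix $\gamma$, depending only on $d,\delta,\theta$, so that the first bound exceeds the second whenever $\tau\le\theta/(8d)$. Then the jet of every homomorphism $\Sym^lT_X\to\OO(\tau lL)$ kills $\mathcal P$.

Fix $x\in C$ with $\eps(L,x)>\delta$. In a suitable frame at $x$, all these homomorphisms vanish to order $m$ on the monomials with $\alpha_2+\dots+\alpha_d\le m$. There are $(\gamma^{d-1}-o(1))r$ such monomials. Since $r-r'=o(1)r$, we get
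$$\mult_xw\ge(\gamma^d-o(1))rl.$$

On the other hand, take $\delta$ rational and restrict $w$ to a general complete intersection curve for the ample class $L-\delta E_x$ on the blow-up of $x$. Since $\wedge^{r'}E\cong\wedge^{r-r'}E^*\otimes\det E$, Lemma \ref{curv} gives
$$\delta^{d-1}\mult_xw\le\bigl(r'\tau l+(r-r')l\cdot2d^2/\delta\bigr)L^d\le(2^d\tau+o(1))rl.$$
This is a contradiction if $\tau$ is small and $j\gg0$.
\end{proof}

\begin{claim}\label{cl3}
The numbers $\eps(L_j,x)$, for $x\in X$ and $j\gg0$, have a positive lower bound.
\end{claim}

\begin{proof}
Suppose that for some rational $\delta>0$ and all $j\gg0$, the complement of $U(L_j/\delta)$ has codimension $\ge e$, where $2\le e\le d$. By Claim \ref{cl1} and induction, it suffices to bound $\eps(L_j,W)$ from below for subvarieties $W$ of codimension $e$. Put $M=L_j/\delta$ and compute degrees with respect to $M$.

Fix $N$, and suppose that for arbitrarily large $j$ some such subvariety has $\eps(M,W)\le c_0\kappa^{-N}$. Its translates are distinct, so all but finitely many meet $U(M)$. Therefore there are $N$ translates $W_1,\dots,W_N$ with
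$$c_0\kappa^{-N}<\eps(M,W_\nu)\le c_0.$$
Define $u_\nu$ by $2^du_\nu^e\deg W_\nu=1/(3\,d!)$. These numbers are bounded in terms of $N$, since $\deg W_\nu\ge(c_0\kappa^{-N})^{d-e}$.

The leading terms of sections of $lM$ of order $a$ along $W_\nu$ lie in a subsheaf of rank $\binom{a+e-1}{e-1}$ of $\Sym^a\Omega_X\otimes\OO(lM)|_{W_\nu}$. If $e<d$, Claim \ref{cl2} shows that for $j\gg0$ and $a\le u_\nu l$, this bundle has $\mumax\le2l\,M.\Gamma$ on a general complete intersection curve $\Gamma\subset W_\nu$. By \eqref{count}, vanishing to order $u_\nu l$ along $W_\nu$ imposes at most $2^du_\nu^el^d\deg W_\nu=l^d/(3\,d!)$ conditions for $l\gg0$. For $e=d$ this bound is clear.

Lemma \ref{small} now gives members of $|M|_\Q$, with no common point in $U(M)$, whose multiplicity along each $W_\nu$ is at least
$$\max(c_0,(u_\nu-1)/6)\ge c_0u_\nu/7.$$
Intersecting $e$ general members of the linear system which they span, we obtain
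$$M^d\ge\sum_\nu(c_0u_\nu/7)^e\deg W_\nu=N\frac{(c_0/7)^e}{3\cdot2^d\,d!}.$$
As $M^d\le(2/\delta)^d$, this bounds $N$.
\end{proof}

We now finish the proof of Theorem \ref{ThCY}. Spread out $(X,\sigma,H)$ to a smooth projective family $\mathcal X\to T$ over a variety $T$ over $\overline{\mathbb F}_p$, with $H$ relatively ample and $\omega_{\mathcal X/T}$ torsion. Call a scheme point of $T$ {\it good} if, along some subsequence, the Seshadri constants of the $L_j$ at all points of its geometric fibre have a positive lower bound. The generic point is good by Claim \ref{cl3}.

Every non-closed good point has a good proper specialization. To see this, map a dense open subset of its closure $T'$ dominantly to an affine space of dimension $\dim T'-1$. A reduced component of the geometric generic fibre of this map is a curve, with infinitely many points lying over non-generic points of $T'$. Enlarge the ground field, shrink this curve, and compactify the induced family. By Lemma \ref{special}, among any $N_0+1$ of these points, one satisfies the bound $\delta'$ for infinitely many $j$.

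Consequently there is a good closed point $t\in T$. Every closed point $x\in\mathcal X_t$ is fixed by some $\sigma^m$ with $m>0$. The fixed scheme of $\sigma^m$ in $\mathcal X$ is locally defined by $d$ equations, so a component through $x$ has dimension $\ge\dim T$. This component does not dominate $T$, because $X$ has no periodic point. Hence its fibre through $x$ contains a curve $C\subset\mathcal X_t$.

The numbers $\sigma^{j*}H.C$ are bounded and $\alpha_j\to0$. So $L_j.C\to0$, which contradicts the goodness of $t$. This proves Theorem \ref{ThCY}. \qed

\section{Proof of Theorem \ref{ThA}}

\begin{lemma}\label{isotriv} (cf.~\cite{PZ})
Let $p>0$. Let $f:Z\to C$ be a smooth projective morphism, with connected fibres of dimension $d$, onto a smooth projective curve. Let $H$ be ample, and suppose that $K_{Z/C}\sim_\Q f^*M$. Then $\deg M\ge0$. If $\deg M=0$, all closed fibres, polarized by the numerical class of $H$, are isomorphic.
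\end{lemma}

\begin{proof}
We may assume that $H$ has Seshadri constants $>1$ on all fibres. Let $F$ be a fibre and $a_0$ the largest real number with $H-a_0F$ nef. Put $L=H-aF$ for a rational $a<a_0$. Wronskians of {\it relative} jets of $lL$ can be chosen not to vanish at any given point. So $L+K_{Z/C}/(d+1)$ is nef. Letting $a\to a_0$, we get $\deg M\ge0$.

Suppose that $\deg M=0$ and that $G\in|H-a_1F|_\Q$ with $a_1>a_0$. Repeat the proof of Lemma \ref{diff} with relative jets, for the divisor $G+(a_1-a)F$ and the points $y$ of a general fibre. We may use a small $\tau>0$ independent of $a$ and $y$. Relative derivatives do not lower the order along $F$. Hence the class $(1+\tau)L-2^{-d}\tau(a_1-a)F$ is non-negative on horizontal curves, so it is nef. This is absurd as $a\to a_0$.

So $H-a_1F$ is not pseudo-effective for $a_1>a_0$. A line subbundle of a pullback of $\SE_l=f_*\OO(lH)$ gives an effective divisor on a base change of $Z$. Pushing it forward, we get $\mumax(\SE_l)\le la_0$.

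For $l\gg0$ and all $e$, Serre vanishing shows that the relative Frobenius trace
$$f_*\OO\bigl((1-p^e)K_{Z/C}+p^elH\bigr)\to{\rm Fr}^{e*}\SE_l$$
is generically surjective. By Fujita vanishing on $Z$, its source has $\mu_{\min}\ge p^ela_0-O(1)$. Hence $\mumin(\SE_l)\ge la_0$.

Thus $\SE_l$ is strongly semistable of slope $la_0$, and $a_0$ is rational. A Veronese subalgebra of $\bigoplus f_*\OO(l(H-a_0F))$ is then a finitely generated algebra of numerically flat bundles. Such bundles form a Tannakian category, in which the fibres at closed points are fibre functors \cite{La2}. Any two of these are isomorphic on a finitely generated subcategory. So the homogeneous coordinate rings of the fibres are isomorphic.
\end{proof}

\begin{setup}
{\bf Proof of Theorem \ref{ThA}.}
Let $X$ be a counterexample of least dimension. By Lemmas \ref{basic} and \ref{abelian}, its covers are counterexamples too. So we may assume that $X$ has a maximal abelian fibration, and a vertical fibration $f:X\to Y$ whose fibre dimension $d$ is the least possible.

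By $(\dagger)$ with $D=0$ and Lemma \ref{psef}, $K_X$ is nef. By Proposition \ref{nefinv}, $K_V\equiv0$. If $Y$ is a point, this contradicts Theorem \ref{ThCY}. So $\dim Y>0$.

By \ref{maxab}, $K_{X/Y}\sim_\Q f^*M$ with $\sigma^*M\sim_\Q M$. The divisor $M$ is nef by Lemma \ref{isotriv}. Make a base change to a cover of $Y$ which is abelian or has a maximal abelian fibration. By Proposition \ref{nefinv}, $M$ is then the pullback of a nef invariant divisor on an abelian variety. Hence there is a smooth equivariant morphism $h:Y\to B'$, with connected fibres, onto an abelian variety, such that $M$ is numerically the pullback of an ample class.

Let $Y_0$ be the geometric generic fibre of $h$. By Lemma \ref{isotriv}, the polarized fibres of $f$ over $Y_0$ are all isomorphic to one variety $V'$. Like $V$, it is non-uniruled and has $q(V')=0$. So its automorphism group has dimension zero. The scheme of polarized isomorphisms with $V'$ is therefore quasi-finite over $Y_0$. It is proper over $Y_0$ by the theorem of Matsusaka and Mumford \cite{MM}, since the fibres are not ruled. Thus the family becomes trivial after a finite surjective base change $I\to Y_0$, with $I$ integral.

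In particular $M|_{Y_0}$ is torsion. So a multiple of $M$ is linearly equivalent to the pullback of an ample divisor on $B'$. Since $M$ is invariant, Lemma \ref{basic} (1) forces $B'$ to be a point. Hence $Y_0=Y$.

Two trivializations over a connected reduced base differ by a constant automorphism of $V'$. So the images in $X$ of the subvarieties $\{v\}\times I$ form a partition which does not depend on any choice. It is therefore $\sigma$-invariant, and it defines an invariant rational fibration. By Lemma \ref{basic}, we get an equivariant morphism $X\to T$ with $\dim T=d$, and $X\to T\times Y$ is a cover.

It follows that $T$ and $Y$ are wild and non-uniruled. Both have smaller dimension than $X$, so they are abelian. By Lemma \ref{abelian}, $X$ is abelian. This contradiction proves Theorem \ref{ThA}. \qed
\end{setup}

\section{Proof of Theorem \ref{ThB}}\label{sect_three}

Let $X$ be a counterexample of least dimension. We may assume that it has a maximal abelian fibration $g:X\to B$, with geometric generic fibre $V$. Recall that $q(V)=0$.

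If $V$ is a curve, then $-K_V$ is ample, contrary to Lemma \ref{notbig}. If $X=V$ is a surface, its $\ell$-adic cohomology lies in even degrees. Then the Lefschetz numbers of the powers of $\sigma$ cannot all vanish, and there is a periodic point. Hence $\dim X=3$ and $\dim B\le1$.

\begin{lemma}\label{nocurve}
No nonzero effective $1$-cycle on $X$ has a periodic numerical class.
\end{lemma}

\begin{proof}
The cycles in the orbit of such a class sweep out an invariant closed set, so they cover $X$. Let $H$ be sufficiently ample and $L=H+\sigma^{m*}H$. Then $\eps(L)$ is bounded independently of $m$. Proposition \ref{fibration} gives an invariant rational fibration whose fibres have positive dimension and bounded $L$-degree. Its base is abelian by the minimality of $X$. So its fibres contain fibres of $g$. By Corollary \ref{radius}, their $L$-degree is unbounded as $m\to\infty$.
\end{proof}

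\begin{proposition}\label{q1}
The base $B$ is not an elliptic curve.
\end{proposition}

\begin{proof}
Suppose that it is. We may assume that $\sigma$ acts on $B$ as a translation of infinite order. By Corollary \ref{radius} and the Hodge index theorem on $V$, the action on $N^1(X)$ has simple eigenvalues $\lambda^{\pm1}$ with $\lambda>1$. All its other eigenvalues have modulus one.

Let $P$ be the least common multiple of the minimal polynomials of $\lambda^{\pm1}$, and put $W=\ker P(\sigma^*)\subset\Pic(X)_\Q$. Since $(\sigma^*-1)^2$ kills $\Pic(B)$, the space $W$ maps isomorphically onto the kernel of $P(\sigma^*)$ in $N^1(X)_\Q$. The action on $W$ is semisimple.

The space $W_\R$ contains the nef classes $\eta_\pm=\lim\lambda^{-m}(\sigma^{\pm m})^*H$. Their sum $\eta$ has positive square on $V$. The curves of $V$ orthogonal to $\eta$ are finite in number and are permuted by $\sigma$, so there are none. The set of points of $B$ over which $\eta$ is ample is thus non-empty, open and invariant. So $\eta$ is $g$-ample, and $W$ contains a $g$-ample divisor $A$.

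By Grothendieck--Riemann--Roch, $M\mapsto\det Rg_*\OO(M)$ defines an equivariant polynomial map $W\to\Pic(B)_\Q$. Its values span a semisimple submodule. A class $x\in\Pic(B)_\Q$ of nonzero degree has $(\sigma^*-1)x\ne0$ and $(\sigma^*-1)^2x=0$. So all the values have degree zero. In other words, $\chi(X,M)=0$ on $W$. In particular the cubic intersection form vanishes on $W$.

For $l\gg0$, the bundle $g_*\OO(lA)$ has degree zero on the elliptic curve $B$. So it has a section after a twist of degree zero, and there is an effective $G\equiv lA$. For $m\gg0$, the divisors $G$ and $\sigma^{m*}G$ have no common component. Their intersection is a nonzero effective $1$-cycle with class in $W\cdot W$.

The module $W\cdot W$ is semisimple and orthogonal to $W$. So its eigenvalues have modulus one, and $\sigma$ has finite order on it by Kronecker's theorem. This contradicts Lemma \ref{nocurve}.
\end{proof}

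\begin{proposition}\label{q0}
The base $B$ is not a point.
\end{proposition}

\begin{proof}
Suppose that it is. By Corollary \ref{radius}, $\sigma^*$ has spectral radius $\lambda>1$ on $N^1(X)$. Wild automorphisms of complex projective threefolds have zero entropy \cite[Theorem 1.5]{OZ}, so $p>0$. A non-trivial invariant rational fibration would have an abelian base, so there is none. By Theorem \ref{ThCY} and Proposition \ref{nefinv}, $K_X$ is not nef.

Let $R$ be a $K_X$-negative extremal ray. By \cite{Ko1}, its contraction is of fibre type, or maps a prime divisor to a point, or is the blow-up of a smooth curve. In the first case the cubic form vanishes on $R^\perp$. There are at most three such rays, so $R$ is periodic, contrary to Lemma \ref{nocurve}.

Let $G$ be the exceptional divisor. The divisors $G_m=\sigma^m(G)$ are distinct. If they were pairwise disjoint, their classes would be linearly independent, since $G.R<0$. So $G\cap G_m$ contains a curve $C$ for some $m>0$. The class of $C$ cannot lie in both $R$ and $\sigma^m(R)$. Hence $G$ is not contracted to a point, and it is a geometrically ruled surface.

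Let $\eta,\eta'$ be nef eigenvectors for the spectral radii $\lambda,\lambda'$ of $\sigma^*$ and its inverse. If $\eta^2\not\equiv0$, then $\lambda^2\le\lambda'$, and symmetrically for $\eta'$. So after possibly inverting $\sigma$, we have $\eta^2\equiv0$. Let $W$ be the smallest rational subspace of $N^1(X)_\R$ containing $\eta$. No positive power of $\sigma^*$ has a rational eigenvalue on $W$, since $\lambda>1$ is an algebraic unit.

We have $\eta|_G\not\equiv0$. Indeed, a linear relation among the translates of $G$ gives nonzero effective divisors $G'\equiv G''$ without common components. If $\eta|_G\equiv0$, then $G'.\eta.H=\eta^2.H=0$ and $G'^2.H\ge0$. The Hodge index theorem would make $\eta$ proportional to the rational class $G'$, which is impossible.

Thus $\eta|_G$ spans an isotropic line $\ell$ in the plane $N^1(G)_\R$. Both isotropic lines are rational, because the line of the ruling is. Hence $W$ restricts to $\ell$, through a rational linear form $\varphi$. The corresponding form for $G_m$ is $\varphi\circ\sigma^{m*}$, which is not proportional to $\varphi$. The form $w\mapsto w.C$ on $W$ is a multiple of both, so it is zero.

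Therefore the class of $C$ on $G$ lies in $\ell^\perp=\ell$, and likewise on $G_m$. In $N_1(X)$, the class of $C$ is proportional to both $\eta.G$ and $\eta.G_m$. So it is an eigenvector of $\sigma^m$. Its eigenvalue is a positive rational unit, hence is $1$. This contradicts Lemma \ref{nocurve}.
\end{proof}

Propositions \ref{q1} and \ref{q0} exclude the remaining cases, and Theorem \ref{ThB} follows.

\end{document}
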